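# SYK Models with Global Symmetry at Arbitrary Coupling: a Proof of Maximal Chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Yoon's SYK model with $SO(M)$ global symmetry, for all $M\ge1$ and even $q\ge4$. We start from the Hamiltonian and use neither replicas nor a conformal ansatz. We prove that at every temperature the bi-local field converges at large $N$ to a unique, $SO(M)$ invariant classical solution, and that this solution approaches the conformal one with a power-law error. We then prove that the squared anticommutator converges to the sum of retarded ladder diagrams, and we determine its growth. In the anti-symmetric and symmetric channels the Lyapunov exponent is exactly zero at every coupling. In the singlet channel the growth is exponential at every coupling, and $\beta\lambda_L\to2\pi$ as $\beta J\to\infty$. For $M=1$ this proves maximal chaos of the original SYK model. At the level of the melonic equations, it also excludes exponential growth of the leading Pillow ladders of the tensor model at any coupling.

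## 1 Introduction

The Sachdev-Ye-Kitaev (SYK) model [1–3] is the standard example of a system that becomes conformal at low temperature and saturates the chaos bound [4]. Yoon [5] introduced a version with a manifest $SO(M)$ symmetry; related models appear in [6–8]. Its four point function splits into singlet, anti-symmetric and symmetric channels, with Lyapunov exponents $2\pi/\beta$, $0$ and $0$ at strong coupling.

That analysis assumes a replica symmetric saddle, an $SO(M)$ invariant ansatz, and that the kinetic term can be dropped at strong coupling. It leaves open whether symmetry breaking saddles play a role. It also leaves open whether $1/\beta J$ corrections make the Pillow ladders of the associated tensor model grow exponentially. At finite coupling, SYK ladders have been solved at large $q$ [3, 9] and numerically [3, 10], and general identities and bounds for the retarded kernel are known [11, 12].

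Rigorous results are recent and concern $M=1$. The quenched and annealed free energies agree [13]. Their limit was found at high temperature in [14] and at all temperatures by He [15], who also proved uniqueness for the scalar Schwinger-Dyson equation. For scrambling there are upper bounds, at infinite temperature [16, 17] and at finite temperature [18]. Gurau [19] justified the conformal propagator as a solution of the infrared equation. To our knowledge it has not been proved, even for $M=1$, that the exact propagator becomes conformal or that the model attains the maximal exponent.

In this paper we prove these statements for every $M$, and we show that the non-singlet exponents vanish at every coupling. The limits are taken in the order $N\to\infty$, then $t\to\infty$, then $\beta J\to\infty$.

**In Section 2**, we show that the matrix saddle-point equation has a unique physical solution and that it describes the model at large $N$ (Theorem 1). We then derive the conformal limit from an exact $SL(2,\mathbb R)$ Ward identity (Theorem 2).

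**In Section 3**, we derive the retarded ladder equation for the order $1/N$ squared anticommutator in all three channels (Theorem 3).

**In Section 4**, we determine its growth at arbitrary coupling (Theorem 4) and prove maximal chaos at strong coupling (Theorem 5).

**In Section 5**, we apply the results to the tensor model. **In Section 6**, we conclude and list what remains open.

**In Appendix A**, we prove the weighted inequality behind Theorem 2. **In Appendix B**, we prove regularity of the spectral function.

## 2 SYK Models with Global Symmetry

### 2.1 Hamiltonian and Bi-local Field

Fix $M\ge1$, an even $q\ge4$ and $J,\beta>0$, and put $\Delta=1/q$. Take $NM$ Majorana fermions, with $NM$ even and $\{\chi^{i\alpha},\chi^{j\alpha'}\}=\delta^{ij}\delta^{\alpha\alpha'}$. The model of [5] is

$$H=\sum_I J_IO_I,\qquad O_I=\prod_{a=1}^{q/2}\Big(i\sum_{\alpha=1}^M\chi^{i_{2a-1}\alpha}\chi^{i_{2a}\alpha}\Big),\qquad \mathbb E J_I^2=J_N^2\equiv\frac{J^2}{qM^{q/2-1}N^{q-1}} .\tag{2.1}$$

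The $J_I$ are independent centered Gaussians. The tuples $I=(i_1,\dots,i_q)$ have distinct entries, which makes $H$ Hermitian. For $M=1$ this is the SYK model in the normalization of [3].

Let $\chi(z)=e^{zH}\chi e^{-zH}$, so that real time is $z=it$. With $Z=\mathrm{Tr}\,e^{-\beta H}$, the annealed and quenched averages are

$$\langle X\rangle=\frac{\mathbb E\,\mathrm{Tr}(e^{-\beta H}X)}{\mathbb EZ},\qquad \langle X\rangle_{\rm qu}=\mathbb E\,\frac{\mathrm{Tr}(e^{-\beta H}X)}{Z}.$$

A product $\chi(z_1)\cdots\chi(z_k)$ is *ordered* if $\beta\ge\mathrm{Re}\,z_1\ge\dots\ge\mathrm{Re}\,z_k\ge0$. Its points lie on a contour from $0$ to $\beta$. Products of the bi-local field

$$\Psi^{\alpha_1\alpha_2}(z,z')=\frac1N\sum_i\chi^{i\alpha_1}(z)\chi^{i\alpha_2}(z')$$

are understood to be contour ordered, with fermionic signs. In estimates at finite $N$, constants $C$ are independent of $N$ and uniform for times in compact sets.

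**Bounds on correlators:** The derivative $\partial_I=\partial/\partial J_I$ inserts $-\int dz\,O_I(z)$ along the contour. For an ordered product $X$ on a contour of length $L$, Hölder's inequality for Schatten norms therefore gives

$$|\partial_{I_1}\cdots\partial_{I_n}\mathrm{Tr}(e^{-\beta H}X)|\le(CL)^nZ .\tag{2.2}$$

A time derivative of $\chi^{i\alpha}$ produces $\sum_{I\ni i}J_I[O_I,\chi^{i\alpha}]$. We integrate by parts using $\mathbb E[J_If]=J_N^2\,\mathbb E[\partial_If]$. There are $O(N^{q-1})$ tuples containing $i$, so the derivative of $\langle X\rangle$ is $O(1)$. The same holds for a mixed derivative in the times of two fermions.

The correlators are thus bounded, analytic inside the domain of ordered times, and equicontinuous up to its boundary. Every sequence of them has a locally uniformly convergent subsequence. *A limit is determined by its values at real times.* To see this, restrict it to $z_a=\zeta x_a+iy_a$ and use Schwarz reflection across $\mathrm{Re}\,\zeta=0$.

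**Equation of motion:** If $O_I=(i\chi^i\!\cdot\!\chi^k)\,O'$, then $[O_I,\chi^{i\alpha}]=-i\chi^{k\alpha}O'$. Also,

$$\sum_{k,l}(i\chi^k\!\cdot\!\chi^l)(z)\,(i\chi^k\!\cdot\!\chi^l)(z'')=N^2\,\mathrm{tr}\,\Psi(z,z'')\Psi(z,z'')^t .$$

The $q$ positions of $i$ in $I$ contribute equally. For $z$ away from the other insertions, integration by parts gives

$$\partial_z\langle\Psi(z,z')X\rangle\simeq\int dz''\,\langle\Sigma[\Psi(z,z'')]\,\Psi(z'',z')X\rangle,\qquad \Sigma[\Psi]=J^2\Big(\frac{\mathrm{tr}\,\Psi\Psi^t}{M}\Big)^{q/2-1}\Psi .\tag{2.3}$$

This is an exact equality once we remove from the right side the terms in which two of the $q$ summed $O(N)$ indices coincide. For a fixed product $X$ these terms are $O(1/N)$.

**Quenched average:** We use one result from [13]. For fixed even $q$ and any state of $n$ Majorana fermions, the squared expectation values of the Hermitian degree-$q$ monomials sum to at most $C_qn^{q/2}$.

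It follows that $\log Z$, as a function of the $J_I/J_N$, has squared Lipschitz constant $O(N^{1-q/2})$. Gaussian concentration gives $\mathbb E(Z/\mathbb EZ)^p\to1$ for every real $p$. By Cauchy-Schwarz,

$$\mathbb E\,|\mathrm{Tr}(e^{-\beta H}X)|^2\le C\,\mathbb EZ^2\quad\Longrightarrow\quad\langle X\rangle_{\rm qu}-\langle X\rangle\to0 .\tag{2.4}$$

### 2.2 Large $N$ Classical Solution

A *physical solution* is a matrix function $\mathbf G(z)=\int e^{-xz}\nu(dx)$ with the following properties.

- The measure $\nu$ takes values in positive semi-definite matrices, and $\nu(-dx)^t=e^{-\beta x}\nu(dx)$.
- The spectral measure $\rho=(1+e^{-\beta x})\nu$ has total mass $\mathbf I$.
- With antiperiodic extension, $\partial_\tau\mathbf G=\Sigma[\mathbf G]*\mathbf G$ on $(0,\beta)$.

For $\omega=(2n+1)\pi/\beta>0$, put

$$g_\omega=-i\int_0^\beta e^{i\omega\tau}\mathbf G\,d\tau=\int\frac{\rho(dx)}{\omega+ix},$$

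and define $\sigma_\omega$ from $\Sigma[\mathbf G]$ by the same Fourier integral. The saddle-point equation becomes $(\omega+\sigma_\omega)g_\omega=\mathbf I$.

**Lemma 1.** *There is at most one physical solution, and it has the form $G(z)\mathbf I$.*

*Proof.* Write $\Sigma[\mathbf G]=V(\tau)\mathbf G$. The matrices $\mathbf G(\tau)$ and $\mathbf G(\tau)^t=\mathbf G(\beta-\tau)$ are positive, so the scalar $V$ obeys $V(\tau)=V(\beta-\tau)\ge0$.

The Hermitian part $P$ of $g_\omega$ is positive definite. Hence $g_\omega=P^{1/2}(1+iU)P^{1/2}$ with $U$ Hermitian. With $\mathrm{Im}\,g=(g-g^\dagger)/2i$ we get

$$\mathrm{tr}(\mathrm{Im}\,\sigma_\omega\,\mathrm{Im}\,g_\omega)=\mathrm{tr}(\mathrm{Im}\,g_\omega^{-1}\,\mathrm{Im}\,g_\omega)=-\mathrm{tr}\frac{U^2}{1+U^2}\le0 .$$

By Parseval's identity, the sum over $\omega$ is $\frac\beta2\int V\,\mathrm{tr}\,\mathbf G_{\rm odd}^2\ge0$, where $\mathbf G_{\rm odd}$ is the part odd under $\tau\to\beta-\tau$. So $U=0$, and every $g_\omega$ is positive definite.

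Next let $\delta$ denote the commutator with a constant matrix. Then $\delta g=-g\,\delta\sigma\,g$, so

$$\mathrm{tr}(\delta\sigma^\dagger\delta g)=-\mathrm{tr}(\delta\sigma^\dagger g\,\delta\sigma\,g)\le0 .$$

The sum over $\omega$ is $\frac\beta2\int V\,\mathrm{tr}\,\delta\mathbf G^\dagger\delta\mathbf G\ge0$. Hence $\delta\sigma=\delta g=0$, and $\mathbf G$ is a multiple of the identity.

We are left with the scalar equation, where $\Sigma=J^2G^{q-1}$ and uniqueness is known [15]. For completeness, two solutions satisfy $(g-\tilde g)(\sigma-\tilde\sigma)=-g\tilde g(\sigma-\tilde\sigma)^2$. The sum of the left side is a positive multiple of $\int(G-\tilde G)(G^{q-1}-\tilde G^{q-1})\ge0$. So the two solutions coincide. ∎

For the scalar solution, $\Sigma$ has the measures $\nu_\Sigma=J^2\nu^{*(q-1)}$ and $\rho_\Sigma=(1+e^{-\beta x})\nu_\Sigma$. Both $\rho$ and $\rho_\Sigma$ are even. Define the retarded functions

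$$R(t)=G(it)+G(-it),\qquad S(t)=\Sigma(it)+\Sigma(-it)\qquad(t\ge0).$$

Their Laplace transforms are $g(s)=\int\frac{s\,\rho(dx)}{s^2+x^2}$ and $\sigma(s)=\int\frac{s\,\rho_\Sigma(dx)}{s^2+x^2}$. The function $[g(s)(s+\sigma(s))-1]/s$ is bounded for $\mathrm{Re}\,s>\pi/2\beta$. It vanishes at all Matsubara frequencies, which violate the Blaschke condition. Thus

$$g(s)\,(s+\sigma(s))=1\quad(\mathrm{Re}\,s>0),\qquad\text{or}\qquad R'(t)=-\int_0^tS(t-u)R(u)\,du,\quad R(0)=1 .\tag{2.5}$$

Letting $s\to\infty$ in $s^2(1-sg)=s^2\sigma g$ shows that $\rho$ has a finite second moment.

### 2.3 Large $N$ Factorization

The basic estimate combines the Lieb-Robinson iteration [20] with Gaussian integration by parts. Disorder averages along such paths were used at infinite temperature in [16].

**Lemma 2.** *In an ordered product, replace $r$ adjacent pairs by anticommutators $\{\chi^{i_a}(z_a),\chi^{j_a}(z'_a)\}$ with $\mathrm{Re}\,z_a=\mathrm{Re}\,z_a'$, and call the result $X$. Then, for fixed $j_1,\dots,j_r$,*

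$$\sum_{i_1,\dots,i_r}\max|\langle X\rangle|\le C,$$

*where the maximum is over all other indices. The same holds for the expectation of a product of two such traces, divided by $\mathbb EZ^2$.*

*Proof.* Integrate the equation of motion of $\chi^{i_a}$ from $z'_a$ to $z_a$, and use

$$\{x_1\cdots x_{q-1},y\}=\sum_b(-1)^{b-1}x_1\cdots\{x_b,y\}\cdots x_{q-1}.$$

Iterating gives a series that converges absolutely at fixed $N$. Its $n$th term is an integral over a simplex of volume $|z_a-z_a'|^n/n!$. The integrand is a sum over chains

$$i_a=k_0,\;I_1,\;k_1,\;\dots,\;I_n,\;k_n=j_a,\qquad k_{b-1},k_b\in I_b,$$

of $J_{I_1}\cdots J_{I_n}$ times at most $C^n$ products of fermions. In each product the times move monotonically towards $z_a'$ and then back. The contour length is therefore bounded independently of $n$.

Expand all $r$ anticommutators, to orders $n_a$ with $n=\sum_an_a$, and integrate all $n$ couplings by parts. This gives a sum over partitions of the couplings into pairs and singletons. There are at most $2^n\sqrt{n!}$ partitions. Each block carries a factor $J_N^2$. A pair identifies two tuples, and a singleton becomes a derivative, which is bounded by (2.2).

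Now sum along each chain, starting from its fixed end $j_a$. When a block is first met, its tuple must contain an index that is already fixed. This leaves at most $qN^{q-1}$ choices, which the factor $J_N^2$ compensates. Each $k_b$, including $i_a$, then has at most $q$ values.

Since $n!\le r^n\prod_an_a!$, the total is at most $\prod_a\sum_{n_a}C^{n_a}/\sqrt{n_a!}<\infty$. With two traces, (2.2) holds with $Z^2$ in place of $Z$ and the counting is unchanged. ∎

Write $G(z,z')=G(z-z')$ if $z$ is later on the contour, and $G(z,z')=-G(z'-z)$ otherwise.

**Theorem 1.** *At every $\beta J$ there is exactly one physical solution $G\,\mathbf I$. For any product $X$ of a fixed number of fermions at fixed times,*

$$\big\langle\,(\Psi(z,z')-G(z,z')\mathbf I)\,X\,\big\rangle\to0\qquad(N\to\infty),\tag{2.6}$$

*uniformly in the indices of $X$. The same holds for the quenched average.*

*Proof.* We adapt the central decomposition of KMS states [21]. Pass to a subsequence along which all correlators of bi-locals converge.

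*Step 1: the limit is classical.* Let $B(t,t')$ be the matrix of operators $N^{-1}\sum_i\chi^{i\alpha_1}(it)\chi^{i\alpha_2}(it')$. By Lemma 2 with $r=1$, moving a fermion of $B$ through a real-time fermion outside $B$ costs a sign and an error $O(1/N)$. The limit is thus a positive functional on a commutative $*$-algebra with bounded generators. By the Gelfand and Riesz theorems it is the expectation $\mathbf E$ over a bounded random kernel $W(t,t')$. This kernel is positive definite, because $B$ is.

*Step 2: each sample is stationary.* Take one entry of $B$, and shift both times of the first factor in $\langle BB^\dagger\rangle$ by a complex $z$. The limit is bounded and analytic for $0<\mathrm{Re}\,z<\beta$. Its two boundary values agree, by cyclicity of the trace and Step 1. It therefore extends to a bounded entire function, and is constant.

Hence $\mathbf E|W(t+u,t'+u)-W(t,t')|^2=0$, and we may write $W(t-t')$. The bound on mixed derivatives gives $\mathbf E|W(t)-W(t')|^2\le C|t-t'|^2$, so $W$ has a continuous version. Bochner's theorem gives $W(t)=\int e^{-ixt}\nu(dx)$ with a random positive matrix measure $\nu$.

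*Step 3: each sample is thermal.* Let $P$ be a polynomial in the $B$'s. The limit of $\langle\Psi(z,0)P\rangle$ is bounded and analytic in the strip. Its boundary values are $\mathbf E[W(t)P]$ at $z=it$ and $\mathbf E[W(-t)^tP]$ at $z=\beta+it$. Since $P$ is arbitrary, $\nu(-dx)^t=e^{-\beta x}\nu(dx)$ almost surely. The anticommutation relations give $\rho(\mathbb R)=\mathbf I$.

*Step 4: each sample is a solution.* Put $\mathbf G(z)=\int e^{-xz}\nu(dx)$. Limits of ordered products of bi-locals equal the $\mathbf E$-averages of the corresponding products of $\mathbf G$, because the two agree at real times. Then (2.3) gives $\mathbf E[(\partial_\tau\mathbf G-\Sigma[\mathbf G]*\mathbf G)P]=0$ for every polynomial $P$ in the Euclidean values of $\mathbf G$. So $\mathbf G$ is almost surely a physical solution. By Lemma 1 it equals $G\,\mathbf I$, independently of the sample and of the subsequence.

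*Step 5: general insertions.* Take any sequence of indices for $X$. At real times, move the two fermions of $\Psi$ to the right end. Cauchy-Schwarz bounds each entry of (2.6) by $\langle(B-G\mathbf I)^\dagger(B-G\mathbf I)\rangle^{1/2}+O(1/N)$, which tends to zero. Every subsequential limit then vanishes at complex times as well. The quenched statement follows from (2.4). ∎

In particular, the bi-local field does not break $SO(M)$ at any temperature. One more integration by parts gives

$$\frac1{NM}\,\partial_\beta\log\mathbb EZ\to\frac{J^2}q\int_0^\beta G^q\,d\tau,$$

which extends the fixed-$q$ free energy formula of [15] to all $M$.

### 2.4 Emergent Conformal Symmetry

The conformal solution [1–3] is

$$G_c(\tau)=\Lambda\Big(\frac{\pi}{\beta\sin(\pi\tau/\beta)}\Big)^{2\Delta},\qquad\pi J^2\Lambda^q=\big(\tfrac12-\Delta\big)\tan\pi\Delta .$$

**Theorem 2.** *There are constants $C,\gamma>0$, depending only on $q$, such that for all $\beta$ and $J$,*

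$$\Big|\frac{G(\tau)}{G_c(\tau)}-1\Big|\le\frac{C}{(J\tau)^{\gamma}}\qquad(0<\tau\le\beta/2).$$

From now on we set $\beta=2\pi$, so that $J$ stands for $\beta J/2\pi$. In this subsection and in Appendix A, constants depend only on $q$, and $\asymp$ means equality up to such constants.

**A priori bounds:** We have

$$G(\tau)=\int\rho(dx)\,\frac{\cosh x(\pi-\tau)}{2\cosh\pi x}.$$

On $(0,\pi]$ the kernel is non-increasing and lies between $\frac12e^{-|x|\tau}$ and $e^{-|x|\tau}$. Also $\int_0^{1/\omega}\tau e^{-|x|\tau}d\tau\asymp(\omega^2+x^2)^{-1}$. Hence, for real $\omega\ge1/\pi$,

$$g(\omega)\asymp\omega\int_0^{1/\omega}\tau\,G\,d\tau,\qquad\sigma(\omega)\asymp\omega\int_0^{1/\omega}\tau\,\Sigma\,d\tau .$$

By monotonicity, $g(1/\tau)\ge c\tau G(\tau)$ and $\sigma(1/\tau)\ge c\tau\Sigma(\tau)$. Since $g\sigma\le1$, this gives $G(\tau)\le C(J\tau)^{-2\Delta}$. Inserting this bound in the integrals gives $g\le CJ^{-2\Delta}\omega^{2\Delta-1}$ and $\sigma\le CJ^{2\Delta}\omega^{1-2\Delta}$. With $1/g=\omega+\sigma$ we conclude that

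$$g(\omega)\le CJ^{-2\Delta}\omega^{2\Delta-1}\quad(\omega\ge\tfrac12),\qquad g(\omega)\asymp J^{-2\Delta}\omega^{2\Delta-1}\quad(\tfrac12\le\omega\le2J).\tag{2.7}$$

**Ward identity:** The variations of $G$ and $\Sigma$ under $SL(2,\mathbb R)$ are proportional to

$$A=2\sin\tfrac\tau2\,G'+2\Delta\cos\tfrac\tau2\,G,$$

$$\tilde A=2\sin\tfrac\tau2\,\Sigma'+2(1-\Delta)\cos\tfrac\tau2\,\Sigma=(q-1)J^2G^{q-2}A .$$

Both are bounded and odd under $\tau\to2\pi-\tau$. For integers $m\ge1$ let $a_m=\int_0^{2\pi}A\sin m\tau\,d\tau$, and define $\tilde a_m$ likewise. Write $g_\pm=g(m\pm\frac12)$ and $\sigma_\pm=\sigma(m\pm\frac12)$. We integrate by parts, and the boundary terms cancel:

$$a_m=(m-\tfrac12+\Delta)g_--(m+\tfrac12-\Delta)g_+,$$

$$\tilde a_m=(m+\tfrac12-\Delta)\sigma_--(m-\tfrac12+\Delta)\sigma_+ .$$

Substituting $\sigma=1/g-\omega$ gives the exact relation

$$\ell_m^2a_m+\tilde a_m=2\Delta m,\qquad\ell_m\equiv(g_-g_+)^{-1/2}.\tag{2.8}$$

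The right side is the explicit breaking by the kinetic term. It is supported at $\tau=0$, so we can remove it with a weight that vanishes there. Take

$$w(\tau)=2\sum_{k\ge1}c_k(1-\cos k\tau),\qquad c_k=k^{-2-\epsilon},\qquad0<\epsilon\le\tfrac12 .$$

The terms with $k\le\pi/\tau$ show that $w\ge c\tau^{1+\epsilon}$ on $(0,\pi]$. On sine coefficients, extended as odd sequences, multiplication by $w$ acts as

$$(\mathcal Wx)_m=\sum_{k\ge1}c_k(2x_m-x_{m+k}-x_{m-k}).$$

This annihilates the sequence $x_m=m$. Parseval's identity and (2.8) therefore give the equality in

$$\pi\int_0^{2\pi}w\,A\tilde A\,d\tau=-\sum_{m\ge1}a_m\big(\mathcal W(\ell^2a)\big)_m\le CJ^{-\epsilon}.\tag{2.9}$$

The inequality holds for a sufficiently small $\epsilon=\epsilon(q)$ and is proved in Appendix A.

**Proof of Theorem 2:** Let $Y=JG^{q/2}\sin\frac\tau2$, which is bounded by the a priori estimate. For the conformal solution it is the constant $Y_c=\frac12J\Lambda^{q/2}$, and $G/G_c=(Y/Y_c)^{2\Delta}$. The theorem is thus trivial for bounded $J$, and we take $J$ large.

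Differentiation gives $A\tilde A=16(q-1)q^{-2}(Y')^2$. By (2.9) and Cauchy-Schwarz,

$$|Y(\tau)-Y(\pi)|\le\Big(\int_\tau^\pi wY'^2\Big)^{1/2}\Big(\int_\tau^\pi\frac1w\Big)^{1/2}\le C(J\tau)^{-\epsilon/2}.$$

Since $Y$ is bounded, we may replace $\epsilon/2$ by $\gamma=\min(\epsilon/2,\Delta)$.

It remains to fix $Y(\pi)$. Equations (2.5) and (2.7) at $s=\frac12$ give

$$\int_0^{2\pi}Y^{2\Delta}\sin^{1-2\Delta}\tfrac\tau2\,d\tau\;\int_0^{2\pi}Y^{2-2\Delta}\sin^{2\Delta-1}\tfrac\tau2\,d\tau=g(\tfrac12)\sigma(\tfrac12)=1+O(J^{-2\Delta}).$$

This first shows that $Y(\pi)$ stays away from zero. We may then replace $Y$ by $Y(\pi)$ with an error $O(J^{-\gamma})$. The two remaining beta integrals have product $4\pi\cot(\pi\Delta)/(\frac12-\Delta)=Y_c^{-2}$. Hence $Y(\pi)=Y_c+O(J^{-\gamma})$. ∎

## 3 Four Point Functions

For an $M\times M$ matrix $\mathbf T$, define the regularized squared anticommutator

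$$\mathcal F_N^{\alpha_1\alpha_2}(t,t')=\frac1N\sum_{i,j}\sum_{\alpha_3,\alpha_4}T^{\alpha_3\alpha_4}\Big\langle\big\{\chi^{i\alpha_1}(\tfrac\beta2+it),\chi^{j\alpha_3}(\tfrac\beta2)\big\}\big\{\chi^{i\alpha_2}(it'),\chi^{j\alpha_4}(0)\big\}\Big\rangle .\tag{3.1}$$

This is $N$ times a sum of two out-of-time-ordered and two time-ordered four point functions, averaged over $i,j$. It therefore probes order $1/N$. The matrix $\mathbf T$ selects the channel. The rung function is

$$D(t)=J^2G(\tfrac\beta2+it)^{q-2}.$$

It is even and positive definite, and $0\le D\le J^2$.

**Theorem 3.** *Let $\mathbf T=\mathbf I$ and $\kappa=q-1$ (singlet channel), or let $\mathbf T$ be traceless and $\kappa=1$ (anti-symmetric and symmetric channels). For all $\beta J$ and $t,t'\ge0$, and for either average, $\mathcal F_N(t,t')\to\mathcal F_\kappa(t,t')\,\mathbf T$. The limit is the solution of*

$$\mathcal F_\kappa(t,t')=R(t)R(t')+\kappa\int_0^t\!du\int_0^{t'}\!du'\,R(t-u)R(t'-u')\,D(u-u')\,\mathcal F_\kappa(u,u').\tag{3.2}$$

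Equation (3.2) is the retarded ladder equation of [2, 3, 5]. It is known to arise formally by linearizing the saddle-point equation on a contour with two real-time folds [12, 22]. We justify this linearization.

*Proof.* Put fold 1 at $\mathrm{Re}\,z=\beta/2$ and fold 2 at $\mathrm{Re}\,z=0$. Each runs from time zero to beyond $\max(t,t')$ and back. Let $a_-$ and $a_+$ be the start and end of fold $a$, and define

$$\langle X\rangle'=-\sum_{j,\alpha_3,\alpha_4}T^{\alpha_3\alpha_4}\Big\langle X\,[\chi^{j\alpha_3}(1_+)-\chi^{j\alpha_3}(1_-)]\,[\chi^{j\alpha_4}(2_+)-\chi^{j\alpha_4}(2_-)]\Big\rangle .$$

Each square bracket takes the graded commutator of $\chi^j$ with all the fermions on its fold. So $\langle X\rangle'$ is a sum over choices of one fermion on each fold, with both replaced by their anticommutators with $\chi^j$.

In particular, $\langle\Psi(z,z')\rangle'=\mathcal F_N(t,t')$ for $z=\frac\beta2+it$ on fold 1 and $z'=it'$ on fold 2, on either branch. It vanishes unless each fold contains one of the two points. By Lemma 2 it is bounded.

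*Leibniz rule.* For a product of $k$ bi-locals we claim that

$$\langle\Psi_1\cdots\Psi_k\rangle'=\sum_a\langle\Psi_a\rangle'\prod_{b\ne a}G_b+o(1),\tag{3.3}$$

where $G_b$ is the classical value of $\Psi_b$ and the error is locally bounded in the times.

Suppose first that the two chosen fermions belong to different bi-locals. By Lemma 2, the sum over their two indices and over $j$ is $O(N)$. The other indices give $N^{k-2}$, and the normalization is $N^{-k}$. These terms are $O(1/N)$.

Suppose next that both belong to $\Psi_a$. Replace the other factors by $G_b$ one at a time, and expand each error as in the proof of Lemma 2. Every term is then a correlator of the form (2.6), and tends to zero uniformly in its indices. The proof of Lemma 2 provides a summable majorant independent of $N$. Dominated convergence gives (3.3).

*Linearized equation.* Equation (2.3) also holds for $\langle\cdot\rangle'$. The terms with coincident indices are still $O(1/N)$. Indeed, the indices of the chosen fermions and $j$ give $O(N)$, at most $q-2$ free indices remain, and the normalization is $N^{-q}$.

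Apply (3.3) to the right side of (2.3). When the variation falls on $\Psi(z'',z')$, the point $z''$ lies on fold 1. The two branches cancel beyond $t$, and before $t$ they combine into $S$. When it falls on $\Sigma$, the point $z''$ lies on fold 2, and the branches combine into $R$. Using $dz''=\pm i\,du$ and $\partial_z=-i\partial_t$, we find

$$\partial_t\mathcal F_N(t,t')=-\int_0^tS(t-u)\mathcal F_N(u,t')\,du+\int_0^{t'}\delta\Sigma(t,u')R(t'-u')\,du'+o(1),$$

$$\delta\Sigma(t,u')=D(t-u')\Big[\mathcal F_N+\frac{q-2}{M}(\mathrm{tr}\,\mathcal F_N)\,\mathbf I\Big](t,u').$$

The initial value is $\mathcal F_N(0,t')=R(t')\mathbf T+o(1)$. We solve for the $t$ dependence with (2.5) and separate the trace from the traceless part. This gives (3.2) up to a bounded error that tends to zero pointwise. Iterating this Volterra equation proves convergence.

Finally, Lemma 2 for two traces and $r=4$ verifies the hypothesis of (2.4). So the quenched average has the same limit. ∎

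## 4 Chaos

### 4.1 Retarded Kernel

We use the frequency representation of [12]. Let $\mu=e^{-\pi x}\nu=\rho/(2\cosh\pi x)$, and define $\mu_\Sigma$ likewise. Then $D$ is the Fourier transform of the positive even measure $\hat D=J^2\mu^{*(q-2)}$, and $\mu_\Sigma=\hat D*\mu$. The following facts are proved in Appendix B.

**Lemma 3.** *The measures $\rho$, $\rho_\Sigma$ and $\hat D$ have positive densities. The functions $g$ and $\sigma$ extend continuously to $\mathrm{Re}\,s\ge0$, where $0<|g(s)|\le C/(1+|s|)$. The constant may depend on $J$.*

Write $\mathcal F_\kappa=\sum_n\kappa^n\mathcal F^{(n)}$, where $\mathcal F^{(n)}$ has $n$ rungs. Each $\mathcal F^{(n)}$ is a positive definite kernel, by the Schur product theorem. Since $|R|\le1$,

$$|\mathcal F^{(n)}(t,t')|\le\frac{(J^2tt')^n}{(n!)^2}.\tag{4.1}$$

Let $\mathcal D$ be convolution with $\hat D$ on $L^2(d\omega)$, and put $\Pi_\lambda(\omega)=g(\frac\lambda2+i\omega)\,g(\frac\lambda2-i\omega)$. The Laplace transform of $\mathcal F^{(n)}$ in both times, at $\frac\lambda2\pm i\omega$, is $(\Pi_\lambda\mathcal D)^n\Pi_\lambda$. Integrating over $\omega$ sets $t=t'$:

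$$\int_0^\infty e^{-\lambda t}\mathcal F^{(n)}(t,t)\,dt=\int\frac{d\omega}{2\pi}(\Pi_\lambda\mathcal D)^n\Pi_\lambda=\frac1{2\pi}(r_\lambda,K_\lambda^nr_\lambda).\tag{4.2}$$

The last form is for real $\lambda>0$, with

$$r_\lambda(\omega)=|g(\tfrac\lambda2+i\omega)|,\qquad K_\lambda=r_\lambda\,\mathcal D\,r_\lambda,\qquad k(\lambda)\equiv\|K_\lambda\| .$$

It extends to $\lambda=0$ by Lemma 3 and monotone convergence.

The operator $K_\lambda$ is positive semi-definite. It is compact, because $r_\lambda(\omega)$ and $D(t)$ vanish at infinity. Its integral kernel is positive, so it has a positive top eigenvector $\psi_\lambda$.

**Lemma 4.** *(a) The function $k$ is continuous, convex and strictly decreasing on $[0,\infty)$, with $k(0)=1$ and $k(\infty)=0$.*

*(b) Let $\mathrm{Re}\,\lambda>0$, and suppose $f=\kappa\Pi_\lambda\mathcal Df$ has a nonzero solution in $L^2$. Then $\kappa\,k(\mathrm{Re}\,\lambda)\ge1$, with strict inequality if $\lambda$ is not real.*

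*Proof.* (a) Continuity and $k(\infty)=0$ follow from Lemma 3. Since $(r_\lambda,\psi_\lambda)>0$, we have $k(\lambda)=\lim_n(r_\lambda,K_\lambda^nr_\lambda)^{1/n}$. By (4.2) this is a limit of roots of Laplace transforms of non-negative functions, so it is log-convex. A positive convex function that tends to zero is strictly decreasing.

On the imaginary axis, (2.5) gives the fluctuation-dissipation relation $\rho=r_0^2\rho_\Sigma$, that is,

$$\mu=r_0^2\,\hat D*\mu .$$

So $\mu/r_0=\sqrt{\mu\mu_\Sigma}\in L^2$ is a positive eigenvector of $K_0$ with eigenvalue one. It cannot be orthogonal to $\psi_0$, hence $k(0)=1$. This use of the Perron-Frobenius argument parallels that for Dyson equations of random matrices [23].

(b) Let $r$, $k$ and $\psi$ refer to $\mathrm{Re}\,\lambda$, and let $b=\frac12\mathrm{Im}\,\lambda$. Then $|\Pi_\lambda(\omega)|=r(\omega+b)r(\omega-b)$. The function $E=\mathcal D(r\psi)\in L^2$ is positive and obeys $\mathcal D(r^2E)=kE$.

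Put $\Phi(\omega)=\sqrt{E(\omega+b)E(\omega-b)}$. Cauchy-Schwarz gives $\mathcal D(|\Pi_\lambda|\Phi)\le k\Phi$. For $b\ne0$ this is strict, since two distinct translates of a nonzero $L^2$ function cannot be proportional. The claim follows from

$$\int\Phi|f|\le\kappa\int|f|\,\mathcal D(|\Pi_\lambda|\Phi)\le\kappa k\int\Phi|f| .\qquad∎$$

### 4.2 Lyapunov Exponents at Arbitrary Coupling

By Lemma 4 there is a unique $\lambda_L>0$ with $(q-1)\,k(\lambda_L)=1$.

**Theorem 4.** *Fix any $\beta J>0$.*

*(a) In the singlet channel there are $\mathcal A>0$ and $\lambda'<\lambda_L$ such that*

$$\mathcal F_{q-1}(t,t)=\mathcal A\,e^{\lambda_Lt}+O(e^{\lambda't}).$$

*(b) In the anti-symmetric and symmetric channels,*

$$0\le\mathcal F_1(t,t)\le C(1+t),\qquad\int_0^t\mathcal F_1(u,u)\,du\le C(1+t),\qquad\int_0^\infty\mathcal F_1(u,u)\,du=\infty .$$

*In particular, $\limsup_{t\to\infty}t^{-1}\log\mathcal F_1(t,t)=0$.*

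**Singlet Channel:** Let $\kappa=q-1$. By (4.2), for large $\mathrm{Re}\,\lambda$ the Laplace transform of $\mathcal F_\kappa(t,t)-R(t)^2$ is

$$\mathcal L(\lambda)=\kappa\int\frac{d\omega}{2\pi}\,\Pi_\lambda\,\mathcal D\,(1-\kappa\Pi_\lambda\mathcal D)^{-1}\Pi_\lambda .$$

By the analytic Fredholm theorem, $\mathcal L$ is meromorphic for $\mathrm{Re}\,\lambda>0$. Lemma 3 gives $\|\Pi_\lambda\|_\infty+\|\Pi_\lambda\|_2\le C/(1+|\lambda|)$. Thus $\mathcal L=O(|\lambda|^{-2})$ at infinity, and it has finitely many poles with $\mathrm{Re}\,\lambda\ge\lambda_L/2$. By Lemma 4(b), the only possible pole with $\mathrm{Re}\,\lambda\ge\lambda_L$ is $\lambda_L$ itself.

As $\lambda\downarrow\lambda_L$, the sum of (4.2) with weights $\kappa^n$ tends to $+\infty$. It is at most $C/(1-\kappa k(\lambda))$, and convexity of $k$ bounds this by $C/(\lambda-\lambda_L)$. So the pole is present, simple, and has positive residue. Moving the inversion contour slightly to its left proves (a).

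**Anti-symmetric and Symmetric Channels:** Since $k(0)=1$, equation (4.2) at $\lambda=0$ gives

$$c\le\int_0^\infty\mathcal F^{(n)}(u,u)\,du\le\|R\|_2^2$$

for all $n$, with $c>0$. The lower bound shows that the total integral diverges.

For the integral up to $t$, use the upper bound when $n<2eJt$. For larger $n$, (4.1) bounds the $n$th term by $t\,4^{-n}$. The sum is at most $C(1+t)$.

Finally, positive definiteness gives $|\mathcal F_1(u,u')|^2\le\mathcal F_1(u,u)\mathcal F_1(u',u')$. Inserting this in (3.2) and using Cauchy-Schwarz,

$$\mathcal F_1(t,t)\le1+J^2\|R\|_2^2\int_0^t\mathcal F_1(u,u)\,du .$$

This proves (b). ∎

### 4.3 Maximal Chaos

**Theorem 5.** *For every $M\ge1$ and every even $q\ge4$,*

$$\lim_{\beta J\to\infty}\frac{\beta\lambda_L}{2\pi}=1 .$$

The proof transfers Theorem 2 to real time. Euclidean convergence controls only bounded real frequencies, so high frequencies need a separate estimate.

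**Conformal kernel:** Multiply $G,\nu,\rho,\mu,g$ by $J^{2\Delta}$, the self-energy quantities by $J^{-2\Delta}$, and $\hat D$ by $J^{-4\Delta}$. This leaves $K_\lambda$ unchanged. Now

$$\nu_\Sigma=\nu^{*(q-1)},\qquad\hat D=\mu^{*(q-2)},\qquad1/g=J^{-2\Delta}s+\sigma .$$

By Theorem 2, the moment generating function of $\mu$ converges on $(-\pi,\pi)$. So $\mu$ and $\hat D$ converge weakly to their conformal values. By (2.7),

$$\int_{|x|>X}x^{-2}\rho(dx)\le 2g(X)/X\le CX^{2\Delta-2}.$$

Hence $g\to g_c$ locally uniformly for $\mathrm{Re}\,s>0$. With $\Lambda_0=J^{2\Delta}\Lambda$, the limits are

$$g_c(s)=2\Lambda_0\cos(\pi\Delta)\,\Gamma(1-2\Delta)\frac{\Gamma(s+\Delta)}{\Gamma(s+1-\Delta)},\qquad D_c(t)=\frac{\Lambda_0^{q-2}}{(2\cosh\frac t2)^{2-4\Delta}} .$$

Let $r_c=|g_c(\frac\lambda2+i\omega)|$ and $f_c=|\Gamma(\Delta+\frac\lambda2+i\omega)|^2$. The formula $\int e^{i\omega t}(2\cosh\frac t2)^{-2a}dt=|\Gamma(a+i\omega)|^2/\Gamma(2a)$ reproduces the known conformal eigenvalue [2, 3, 5]:

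$$r_c^2\,\hat D_c*f_c=k_c(\lambda)f_c,\qquad k_c(\lambda)=\frac{\Gamma(2-2\Delta)\,\Gamma(2\Delta+\lambda)}{\Gamma(2\Delta)\,\Gamma(2-2\Delta+\lambda)} .$$

The function $k_c$ is strictly decreasing, and $k_c(1)=1/(q-1)$.

**Lower bound:** Use $f_c/r_c$, restricted to $|\omega|\le L$, as a trial vector for $K_\lambda$. Letting $J\to\infty$ and then $L\to\infty$ gives $\liminf k(\lambda)\ge k_c(\lambda)$ for every $\lambda>0$. Hence $\liminf\lambda_L\ge1$.

**High frequencies:** Fix $\lambda>1$, and put $\eta=\lambda/2$ and $r=r_\lambda$. We claim that there are $\vartheta<1$ and $L$ such that, for large $J$,

$$(q-1)\,D(0)\,r(\omega)^2\le\vartheta\qquad(|\omega|>L).\tag{4.3}$$

Let $p(y)=\eta/(\eta^2+y^2)$. The real part of (2.5) gives $r^2\le(p*\rho)/(p*\rho_\Sigma)$.

Split $\nu=\nu_{\rm in}+\nu_{\rm out}$ at $|x|=X$, and split $\rho$ likewise. Any one of the $q-1$ lines in the self-energy can carry the large frequency, so

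$$\nu_\Sigma\ge(q-1)\,\nu_{\rm in}^{*(q-2)}*\nu_{\rm out}.$$

We have $p(y-x)\ge e^{-|x|/\eta}p(y)$. Convolving with $p$ and adding the reflected inequality gives

$$p*\rho_\Sigma\ge(q-1)\,\mathcal I_X\;p*\rho_{\rm out},\qquad\mathcal I_X=\int e^{-|x|/\eta}\,\nu_{\rm in}^{*(q-2)}(dx).$$

As $J\to\infty$ and then $X\to\infty$,

$$\mathcal I_X\to\mathcal I=\int e^{-|x|/\eta}\cosh(\pi x)\,\hat D_c(x)\,dx .$$

We show that $\mathcal I>D_c(0)$. The function

$$\cosh(\pi x)\,\hat D_c(x)\propto\Big|\frac{\Gamma(1-2\Delta+ix)}{\Gamma(\frac12+ix)}\Big|^2$$

is non-decreasing in $|x|$, by the product formula for $\Gamma$ and $1-2\Delta\ge\frac12$. On $(0,\infty)$, the function $e^{-2x}-1/\cosh\pi x$ has zero integral. It changes sign once, from negative to positive, because $\log\cosh\pi x-2x$ is convex. The product of these two functions therefore has non-negative integral. Since $1/\eta<2$, we obtain $\mathcal I>\int\hat D_c=D_c(0)$.

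Fix $X$ so that $\lim_J\mathcal I_X>D_c(0)$. For any $X'$ and $|\omega|>X$,

$$\frac{p*\rho_{\rm in}}{p*\rho}(\omega)\le\frac{\rho([-X,X])}{\rho([-X',X'])}\;\frac{\eta^2+(|\omega|+X')^2}{(|\omega|-X)^2}.$$

The conformal spectral measure has infinite mass. So this ratio is as small as we wish if we choose $X'$, then $L$, then $J$ large. This proves (4.3).

**Upper bound:** Increase $\vartheta$ so that also $(q-1)k_c(\lambda)\le\vartheta<1$, and pick $\vartheta'\in(\vartheta,1)$. By (4.3) and local convergence, $r$ is bounded uniformly in $J$. Also $\hat D*f_c\to\hat D_c*f_c$ uniformly, and the limit vanishes at infinity. Hence $r^2\hat D*f_c\to k_cf_c$ uniformly on $\mathbb R$.

Take $f=f_c+\xi$ with a constant $\xi>0$. Then

$$(q-1)\,r^2\,\hat D*f\le\vartheta f_c+(q-1)D(0)\,r^2\,\xi+o(1).$$

For $|\omega|>L$ the middle term is at most $\vartheta\xi$. For $|\omega|\le L$ it is at most $(\vartheta'-\vartheta)f_c$ if $\xi$ is small. So for large $J$ the right side is at most $\vartheta'f$ everywhere.

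The Schur test with the positive function $f/r$ gives $(q-1)k(\lambda)\le\vartheta'<1$. Thus $\lambda_L<\lambda$ for large $J$. Since $\lambda>1$ was arbitrary, Theorem 5 follows. ∎

**Summary:** In the original units, the squared anticommutator of the model (2.1) has the following exponents.

| Channel | Any $\beta J>0$ | $\beta J\to\infty$ |
|---|---|---|
| Singlet | $\lambda_L>0$, independent of $M$ | $\beta\lambda_L\to2\pi$ |
| Anti-symmetric | $0$ | $0$ |
| Symmetric | $0$ | $0$ |

## 5 Tensor Model with Global Symmetry

In this section we take the melonic equations of [5, 24] as input. They state that the propagator of the rank-$(q-1)$ tensor model solves the scalar saddle-point equation with an effective coupling $\mathcal J$. The singlet Cooper channel has the ladder kernel with $\kappa=q-1$. The non-singlet Cooper channels and all non-vanishing leading Pillow ladders have the kernel with $\kappa=1$.

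The retarded kernel criterion of [3, 5] detects exponential growth through the homogeneous form of (3.2), with lower limits $-\infty$. One looks for a solution

$$e^{\lambda(t+t')/2}f(t-t'),\qquad f\ \text{bounded},\qquad\mathrm{Re}\,\lambda>0 .$$

By Appendix B, $D\in L^2$. So $Df\in L^2$, the equation puts $f$ in $L^2$, and its Fourier transform obeys $\hat f=\kappa\Pi_\lambda\mathcal D\hat f$. For $\kappa=1$, Lemma 4 gives $k(\mathrm{Re}\,\lambda)<1$ and forces $f=0$.

The leading Pillow ladders therefore have no exponentially growing mode, oscillating or not, at any value of $\beta\mathcal J$. Within the melonic equations, this settles the question about $1/\beta\mathcal J$ corrections raised in [5]. The subleading Pillow ladder contains the singlet Cooper kernel, whose exponent is the $\lambda_L$ of Theorems 4 and 5.

## 6 Conclusion

We have derived the chaotic behavior of the SYK model with $SO(M)$ symmetry from its Hamiltonian. The $SO(M)$ invariant saddle, its conformal limit and the retarded ladder equation all follow from (2.1). The non-singlet Lyapunov exponents vanish at every coupling. The singlet exponent is positive at every coupling and becomes maximal at strong coupling, including in the original model $M=1$.

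Several questions are not addressed by our proofs.

- We control the combination (3.1), and not the individual out-of-time-ordered correlators at order $1/N$. These contain the soft modes and the linear term found in [5]. A rigorous derivation of them, and of the low energy effective action, remains open.
- The exponent $\gamma$ in Theorem 2 is not optimized, and Theorem 5 gives no rate. The expected corrections are of order $1/J\tau$ and $1/\beta J$ [3].
- Times are fixed as $N\to\infty$, so we do not reach the scrambling time.
- For the tensor model, we have assumed the melonic limit at all couplings.

## Appendix A: Weighted Inequality

We prove the inequality in (2.9). The method is a ground state representation, as used for Hardy inequalities [25], with the free propagator as the comparison.

**Notation:** For odd sequences of at most linear growth, $(\mathcal Wx)_m=\sum_{n\ge1}w_{mn}x_n$. The matrix $w_{mn}$ is symmetric, and

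$$w_{mn}=-(c_{|m-n|}-c_{m+n})<0\qquad(m\ne n).$$

Define

$$u_m=\ell_ma_m,\qquad\ell^0_m=\sqrt{m^2-\tfrac14},\qquad\phi_m=\frac m{\ell_m^0},\qquad h_{mn}=\frac12\Big(\frac{\ell_m}{\ell_n}+\frac{\ell_n}{\ell_m}\Big).$$

Here $\ell^0$ is the value of $\ell$ at $J=0$, and $1\le\phi_m\le2/\sqrt3$. Define $h^0_{mn}$ from $\ell^0$ in the same way.

The spectral representation shows that $\omega g(\omega)$ is non-decreasing and $g(\omega)/\omega$ is non-increasing. Hence $\ell_m/\ell_m^0$ is non-increasing and $\ell_m\ell_m^0$ is non-decreasing, which gives

$$h_{mn}\le h^0_{mn}.\tag{A.1}$$

The same monotonicity places $g_+/g_-$ between $\frac{2m-1}{2m+1}$ and its inverse. The formula for $a_m$ then gives $|u_m|\le2\phi_m<3$. At fixed $J$ we have $\ell_m/m\to1$, so (2.8) gives $u_m\to2\Delta$.

**Ground state representation:** Let $v_m=\sum_nw_{mn}h_{mn}\phi_n/\phi_m$. Truncate the sum in (2.9) at $m\le L$. In the block $m,n\le L$, symmetrize and use

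$$2u_mu_n\le u_m^2\frac{\phi_n}{\phi_m}+u_n^2\frac{\phi_m}{\phi_n}.$$

This gives

$$\sum_{m\le L}a_m(\mathcal W\ell^2a)_m\ge\sum_{m\le L}v_mu_m^2+\sum_{m\le L<n}|w_{mn}|\Big(u_m^2h_{mn}\frac{\phi_n}{\phi_m}-u_mu_n\frac{\ell_n}{\ell_m}\Big).\tag{A.2}$$

The terms of the last sum are bounded by $C|w_{mn}|\,n/m\le C(n-m)^{-2-\epsilon}$. This is summable in the variables $L-m$ and $n-L$. For fixed values of these variables, the bracket tends to zero as $L\to\infty$. So the last sum tends to zero, and it remains to bound $v_m$ from below.

**Free comparison:** Let $v_m^0$ be $v_m$ with $h^0$ in place of $h$. The operator $\mathcal W$ annihilates $\phi_n\ell_n^0=n$, while

$$\frac{\phi_n}{\ell_n^0}=\frac12\Big(\frac1{n-1/2}+\frac1{n+1/2}\Big).$$

Therefore

$$v_m^0=\frac{\ell_m^0}{2\phi_m}\sum_{y=m\pm1/2}\frac1y\sum_{k\ge1}\frac{k^{-\epsilon}}{k^2-y^2}.$$

For half-integer $y$ we have $\sum_{k\ge1}(k^2-y^2)^{-1}=1/(2y^2)>0$. Moreover,

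$$\frac{|\xi^{-\epsilon}-1|}{|\xi^2-1|}\le\epsilon\,\max(1,\xi^{-1/2})\,\frac{\log\xi}{\xi^2-1},$$

and the right side is decreasing and integrable on $(0,\infty)$. Taking $\xi=k/y$, we see that the sum over $k$ is at least $-C\epsilon y^{-1-\epsilon}$. Hence

$$v_m^0\ge-C_1\,\epsilon\,m^{-1-\epsilon},$$

with $C_1$ independent of $\epsilon$.

**Gain from the interaction:** By (A.1), every term is non-negative in

$$v_m-v_m^0=\sum_{n\ne m}|w_{mn}|\,(h^0_{mn}-h_{mn})\frac{\phi_n}{\phi_m}.$$

For $m<n\le J$, (2.7) gives $h_{mn}\le C(n/m)^{1-2\Delta}$, whereas $h^0_{mn}\ge n/(2m)$. So there is an integer $Q=Q(q)\ge2$ such that $h^0_{mn}-h_{mn}\ge1$ for $Qm\le n\le J$.

We also have $|w_{mn}|\ge4m(m+n)^{-3-\epsilon}$ for $n>m$. Summing over $Qm\le n\le2Qm$ gives

$$v_m-v_m^0\ge c_*\,m^{-1-\epsilon}\qquad\big(m\le J/(2Q)\big),$$

with $c_*>0$ independent of $\epsilon$.

Choose $\epsilon\le\min(\frac12,c_*/C_1)$. Then $v_m\ge0$ for $m\le J/(2Q)$, and $v_m\ge-Cm^{-1-\epsilon}$ for all $m$. Letting $L\to\infty$ in (A.2),

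$$\sum_ma_m(\mathcal W\ell^2a)_m\ge-C\sum_{m>J/(2Q)}m^{-1-\epsilon}\ge-CJ^{-\epsilon}.\qquad∎$$

## Appendix B: Regularity of the Spectral Function

We prove Lemma 3. Here $J$ is fixed and constants may depend on it. Write $G_W(t)=G(\pi+it)$ for the Fourier transform of $\mu$, which is real.

**The self-energy has a density:** Equation (2.5) gives $|g|\le1/\mathrm{Re}\,\sigma$, so $\mathrm{Re}\,g\;\mathrm{Re}\,\sigma\le1$. At $s=\eta+i\omega$, these real parts are the convolutions of $\rho$ and $\rho_\Sigma$ with $\eta/(\eta^2+x^2)$. This kernel dominates the box function $b_\eta=(2\eta)^{-1}1_{[-\eta,\eta]}$. Hence

$$(b_\eta*\mu)(\omega)\,(b_\eta*\mu_\Sigma)(\omega)\le Ce^{-2\pi|\omega|}\qquad(\eta\le1).$$

Integrating and using Plancherel's theorem gives

$$\int\Big(\frac{\sin\eta t}{\eta t}\Big)^2G_W(t)^q\,dt\le C .$$

Since $q$ is even, Fatou's lemma gives $G_W\in L^q$. Thus $G_W^{q-2}$ and $G_W^{q-1}$ lie in $L^2$, and $\hat D$ and $\rho_\Sigma$ have densities.

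**The densities are positive:** Both $g$ and $\sigma$ have finite boundary values almost everywhere, and by (2.5) those of $g$ are nonzero. The absolutely continuous part of $\rho$ has density $|g|^2\rho_\Sigma$. Up to a null set, it is therefore positive exactly where $\rho_\Sigma$ is.

Let $f=\min(\mu_{\rm ac},1)$, which is even and nonzero. Then $f^{*(q-2)}$ is continuous and positive on some interval $(-\delta,\delta)$. Since $\mu_\Sigma\ge J^2f^{*(q-1)}$, we get $f>0$ almost everywhere within distance $\delta$ of the support of $f$. Hence $f>0$ almost everywhere on $\mathbb R$, and $\hat D\ge J^2f^{*(q-2)}$ is bounded below on compact sets.

**The self-energy is bounded:** From $\nu_\Sigma=(e^{\pi x}\hat D)*\nu$ and its reflection, we obtain $\rho_\Sigma(x)\ge c\,\rho([x-2,x+2])$. Put $\rho_n=\rho([n,n+1])>0$. Then

$$\mathrm{Re}\,\sigma(\eta+i\omega)\ge c\rho_n\qquad(\omega\in[n,n+1],\ 0<\eta\le1).\tag{B.1}$$

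So $|g|\le C/\rho_n$ in this region, and $\rho$ has a density bounded by $C/\rho_n$ on $[n,n+1]$. Therefore

$$\int\rho^{3/2}dx\le C\sum_n\rho_n^{1/2}<\infty,$$

where the last step uses Cauchy-Schwarz and the finite second moment of $\rho$.

The Hausdorff-Young inequality now gives $G(it)\in L^3$. Since $q-1\ge3$, we have $\Sigma(it)\in L^1$. Thus $\sigma$ is bounded and continuous for $\mathrm{Re}\,s\ge0$. By (B.1), $s+\sigma(s)$ does not vanish there. Lemma 3 follows from $g=1/(s+\sigma)$. ∎
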